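\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\pdb}{\bar\partial}
\newcommand{\Xsf}{X^{\mathrm{sf}}_q}
\newcommand{\osf}{\omega_{\mathrm{sf}}}
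\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[A non-formal version of Fukaya's conjecture]{Areas of walls and a non-formal version of Fukaya's conjecture in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fukaya conjectured that the semi-flat complex structure on an SYZ fibration can be corrected by a Maurer--Cartan solution whose Fourier modes concentrate along gradient flow trees, and that the corrected structure compactifies. Chan, Leung and Ma proved a version over formal power series, for a relaxed notion of scattering diagram. We prove a version for actual complex structures and for the scattering diagrams of Gross and Siebert, in every dimension. For small $q\in\CC^*$ we construct an exact Maurer--Cartan solution on the semi-flat manifold, outside a shrinking neighborhood of the singular locus. Each Fourier mode converges to the corresponding term of the diagram, and the corrected manifold embeds in the compact fiber $X_q$ as an open set of almost full volume. The main step is a positivity theorem for the areas of the walls of a consistent diagram.
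\end{abstract}

\maketitle

\section{Introduction}

In the SYZ picture \cite{SYZ}, a Calabi--Yau manifold near a large complex structure limit is a torus fibration over an affine manifold with singularities. The smooth part of the fibration carries the semi-flat complex structure, which in general does not extend over the singular fibers. Fukaya \cite{Fuk} proposed that the necessary correction is governed by a multi-valued Morse theory on the base, the same one that should count holomorphic disks in the mirror. On the complex side his prediction \cite[Conj.~5.3]{Fuk} has three parts:
\begin{itemize}
\item on the semi-flat manifold there is a solution $\phi$ of the Maurer--Cartan equation
\begin{equation}\label{eq:MC}
\pdb\phi+\tfrac12[\phi,\phi]=0;
\end{equation}
\item the Fourier modes of $\phi$ are asymptotic to delta forms along gradient flow trees;
\item the complex structure defined by $\phi$ can be compactified.
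\end{itemize}

Kontsevich--Soibelman \cite{KS} and Gross--Siebert \cite{GS} encoded the trees in consistent scattering diagrams. They used these to glue rigid analytic spaces and formal families without solving \eqref{eq:MC}. For simple singularities, Ruddat--Siebert \cite{RS} showed that the Gross--Siebert families are completions of analytic ones. Chan, Leung and Ma related scattering diagrams to the Maurer--Cartan equation, locally in \cite{CLM1} and globally in \cite{CLM}. Their theorem \cite[Thm.~1.1]{CLM} gives a Maurer--Cartan solution which smooths a maximally degenerate Calabi--Yau variety $X_0$ over $\CC[[q]]$ and from which a consistent scattering diagram can be extracted.

That theorem differs from the conjecture in two respects. First, the solution is a formal series whose coefficients are asymptotic classes of forms, so it defines no complex structure at $q\ne0$. Second, the diagram is of a relaxed kind \cite[Rem.~1.2]{CLM}. It may have infinitely many walls at a fixed order, and its exponents need not be tangent to the walls, so the walls need not consist of gradient lines. The proof also assumes strong simplicity, the vanishing of $H^1(B,\mathbb Q)$ (since removed by Felten \cite{Fel}), and the existence of a contraction map \cite[\S3.3]{CLM} that is constructed there in dimension at most three.

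In this paper we produce actual complex structures whose asymptotics are given by the Gross--Siebert diagram itself, with none of these three assumptions. Let $X_0$ be a projective toric log Calabi--Yau space of dimension $n\geq2$, with intersection complex $(B,\sP)$ and multi-valued convex function $\varphi$. Let $\sD$ be a consistent scattering diagram in the sense of \cite{GS}, and $\fX$ the family over $\CC[[q]]$ that it defines.

Fukaya's setting requires a Hessian metric. We take any \emph{admissible potential} $K$ in the class of $\varphi$ (Definition \ref{def:adm}), and let $B_0\subset B$ be the set where $K$ is smooth and non-degenerate. For $q\in\CC^*$ with $|q|=e^{-1/\hbar}$, it defines a semi-flat K\"ahler manifold $(\Xsf,\osf)$ fibered over $B_0$. A monomial $z^m$ on $\Xsf$ has size $e^{-a(m)/\hbar}$. The \emph{areas} $a(m)$ are the branches of the multi-valued Morse function, and a wall carrying $z^m$ is a union of gradient segments of $a(m)$.

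For a wall $\bw$ with function $f_\bw$ and primitive normal $\sn$, write $\log f_\bw=\sum_m c_{\bw,m}z^m$. Let $\partial_{\sn}$ be the invariant vector field given by $\sn$, and let $\delta_\bw$ be the current of integration over $\bw$, cooriented by $\sn$.

\begin{theorem}\label{thm:main}
There are open sets $B_\hbar\Subset B_0$, exhausting $B_0$ as $\hbar\to0$, and for all small $q\in\CC^*$ a smooth solution $\phi_q$ of \eqref{eq:MC} on $\Xsf|_{B_\hbar}$, with the following properties.
\begin{enumerate}
\item There is an open holomorphic embedding $F_q$ of $(\Xsf|_{B_\hbar},\phi_q)$ into a projective variety $X_q$. Here $X_q$ is the fiber over $q$ of an analytic deformation of $X_0$ that agrees with $\fX$ modulo $q^{N(\hbar)}$, and $N(\hbar)\to\infty$. If $\fX$ is the completion of a proper flat analytic family, $X_q$ can be taken to be the fiber of that family.

\item In a chart, let $\phi_q=\sum_m z^m\alpha_m^{0,1}$ be the Fourier series in the fiber angles and $\arg q$, so that $\alpha_m$ is an $\hbar$-dependent $1$-form on the base with values in the invariant vector fields. On compact subsets of $B_0$ we have, as currents,
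\begin{equation}\label{eq:modes}
\alpha_m=\sum_{\bw}c_{\bw,m}\,\delta_\bw\otimes\partial_{\sn}+O(\hbar^{1/2})\qquad\text{for every }m.
\end{equation}
Outside an $O(\hbar^{1/2})$-neighborhood of finitely many walls, $\alpha_m=O(e^{-E/\hbar})$ for all $E$. For each $E$, the sum of all but finitely many modes is $O(e^{-E/\hbar})$.

\item There are K\"ahler forms $\omega_q$ on $X_q$, in the class of the polarization, such that $F_q^*\omega_q-\osf\to0$ smoothly over compact subsets of $B_0$. The volume of the complement of the image of $F_q$ tends to the affine volume of $B\setminus B_0$.
\end{enumerate}
Moreover, there is always an admissible potential for which $B\setminus B_0$ lies in a polyhedral set of codimension two.
\end{theorem}

The sum in \eqref{eq:modes} is over the walls of a sufficiently high truncation of $\sD$. Thus the whole diagram, to all orders, is recovered from the solutions $\phi_q$. A consistent diagram exists whenever $X_0$ is locally rigid, in particular when $(B,\sP)$ is positive and simple \cite{GS}. Combining this with \cite{RS} gives the following statement, which covers the setting of \cite{CLM}.

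\begin{corollary}
Let $(B,\sP)$ be orientable, positive and simple, and let $X_0$ be projective. Then Theorem \ref{thm:main} holds for the canonical Gross--Siebert diagram, with $X_q$ the fibers of a single analytic Calabi--Yau degeneration of $X_0$. For a suitable $K$, the volume of the complement of the image of $F_q$ tends to zero.
\end{corollary}

Here is an outline of the proof. The diagram is built order by order in $q$, whereas on $\Xsf$ the size of a monomial is measured by its area. The two filtrations are not obviously related, since for $n\geq 3$ the walls run into the singular locus and the slab functions are corrected across it. In Theorem \ref{thm:pos} we show that consistency alone forces all areas to be non-negative. For ordinary walls we trace a term back along its gradient line. For slabs this does not suffice, and we use a continuation argument in the Legendre dual of the codimension one cell. Since $K$ may be perturbed, non-negativity improves itself to a linear lower bound. It follows that the theta functions of Gross--Hacking--Siebert \cite{GHS} behave as peak sections (Proposition \ref{prop:peak}).

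In \S\ref{sec:formal} we average the wall-crossing transformations over balls of radius $\hbar^{1/2}$. This replaces the diagram by a smooth flat connection, whose Cayley transform is the asymptotic series for $\phi_q$. The averaged theta functions, once truncated, map $\Xsf$ to projective space very close to $X_q$. In \S\ref{sec:exact} we project this map onto $X_q$ and pull back the complex structure. The result satisfies \eqref{eq:MC} exactly, because it is integrable.

\begin{remark}
We do not define $\phi_q$ over $B\setminus B_\hbar$, give a rate for the exhaustion, or describe the complement of the image of $F_q$ beyond its volume. As in \cite{CLM}, the weighted counts of gradient trees are represented by the coefficients of the diagram. Unlike \cite{CLM}, we take the existence of the diagram from \cite{GS} as an input.
\end{remark}

\begin{remark}
Several tools are borrowed. The growth of orders along gradient lines is central to \cite{KS,GS}. The average in \S\ref{sec:formal} is the center of mass on a nilpotent group \cite{BK}, and the projection in \S\ref{sec:exact} follows the pattern of Elkik's approximation theorem \cite{Elk}. Gluing a semi-flat potential to a Fubini--Study potential is a technique used by Li \cite{Li1}. By work of Li \cite{Li2} and Blum--Liu \cite{BL}, polarized maximal degenerations are now known to carry special Lagrangian fibrations on regions of almost full measure. Those results concern the leading semi-flat behavior of the Ricci-flat metric, while Theorem \ref{thm:main} concerns the exponentially small corrections to the complex structure.
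\end{remark}

\section*{List of notations}

\begin{center}
\begin{tabular}{lll}
$U_v$, $\tau_x$ & \S\ref{ss:charts} & open star of a vertex, smallest cell containing $x$\\
$e$, $m$, $\ord_\sigma$ & \S\ref{ss:charts} & exponent, exponent of degree zero, order on $\sigma$\\
$f_{\rho,v}$, $\Delta(\rho)$, $m_v$ & \S\ref{ss:charts} & initial slab function, its Newton polytope and vertices\\
$\sD_k$, $f_\bw$, $\Theta_\bw$ & \S\ref{ss:diag} & diagram of order $k$, wall function, wall crossing\\
$\vartheta_p$ & \S\ref{ss:theta} & theta function\\
$K=\varphi+g$, $W_v$ & \S\ref{ss:adm} & potential, its regular locus in the chart at $v$\\
$a_x$, $a_\ell$ & \S\ref{ss:adm} & area at a point, area in a frame\\
$P_U$, $\GG_U$ & \S\ref{ss:peak}, \S\ref{ss:avg} & monoid and group attached to a small ball\\
$[\,\cdot\,]_E$ & \S\ref{ss:sf} & truncation at area $E$
\end{tabular}
\end{center}

\section{Gross--Siebert's scattering diagrams and theta functions}\label{sec:GS}

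This section states the facts that we use from \cite{GS,GHS}. See also \cite[\S2]{CLM}.

\subsection{Charts and exponents}\label{ss:charts}
Let $(B,\sP)$ be a compact integral tropical manifold of dimension $n\ge2$ without boundary, in which cells intersect in cells. Let $\varphi$ be a strictly convex multi-valued integral piecewise affine function. Let $X_0$ be a positive toric log Calabi--Yau space obtained from these data by the cone construction, with normalized slab functions. As in \cite[\S3.1]{CLM} we assume that the gluing data are projective, so that the cells define an ample line bundle $L$ on $X_0$.

The letters $\sigma,\rho,v$ denote cells of dimension $n,n-1,0$, and $\tau_x$ is the smallest cell containing $x$. The \emph{chart at $v$} realizes the cells through $v$ as lattice polytopes in $M_\R$, where $M=\Z^n$ and $v=0$. It identifies $U_v=\{x: v\in\tau_x\}$ with an open set. Fix a representative $\varphi_v$ of $\varphi$, and let $\varphi_{v,\sigma}$ be its affine piece on $\sigma\ni v$.

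An \emph{exponent of degree $d$} is a triple $e=(\bar e,d,h)\in M\oplus\Z\oplus\Z$. It gives a monomial $z^e$, and $q=z^{(0,0,1)}$. The letter $m$ is reserved for degree zero. For an affine function $\ell$ put
\[
\ell(e)=\langle\dd\ell,\bar e\rangle+d\,\ell(0),\qquad \ord_\sigma e=h-\varphi_{v,\sigma}(e).
\]
Thus $\ell(e)=d\,\ell(\bar e/d)$ if $d>0$. Affine functions act on vectors through their linear parts. Over $\sigma$, the exponents of two charts are identified so that $\ord_\sigma$ and the pairing with affine functions on $\sigma$ are preserved. The monomials are identified up to a character, which comes from the gluing data and is trivial on $q$.

For $v\in\rho$, the \emph{initial slab function} $f_{\rho,v}$ has constant term $1$. Its other exponents have order zero on the two cells $\sigma_\pm\supset\rho$ and point from $v$ into $\rho$. Its Newton polytope is $\Delta(\rho)-m_v$, where $\Delta(\rho)=\mathrm{Conv}\{m_v:v\in\rho\}$ is a polytope in the tangent space of $\rho$. Let $\zeta$ be a vector of $\sigma_+$ at lattice height one over $\rho$, and let $\zeta_v$ be the vector of $\sigma_-$ equal to it in the chart at $v$. The monodromy formula is
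\begin{equation}\label{eq:mono}
\zeta_{v'}-\zeta_v=m_{v'}-m_v .
\end{equation}
This vector is tangent to every face of $\rho$ containing $v$ and $v'$. Hence, for an affine function $y$ and a face $\tau\subseteq\rho$,
\begin{equation}\label{eq:max}
y|_\tau\text{ is maximal at }v\quad\Longrightarrow\quad y(m_v)\ge y(m_{v'})\text{ for all vertices }v'\in\tau .
\end{equation}

\subsection{Scattering diagrams}\label{ss:diag}
A \emph{consistent scattering diagram} is a compatible sequence $\sD=(\sD_k)_{k\ge0}$ of structures in the sense of \cite[\S2]{GS}, with $\sD_k$ consistent to order $k$. After subdividing, multiplying the functions on overlapping walls and truncating, it has the following form.

Each $\sD_k$ is a finite complex of rational $(n-1)$-dimensional polytopes $\bw$, the \emph{walls}. Each wall lies in a cell, and the walls cover the $(n-1)$-skeleton. Those in the skeleton are \emph{slabs}, and we call the others \emph{ordinary}. The $(n-2)$-dimensional faces are \emph{joints}. In the chart at any vertex of the smallest cell containing it, $\bw$ carries a polynomial $f_\bw$. The exponents $m$ of $f_\bw-1$ are the \emph{terms} of $\bw$. Each $\bar m$ is tangent to $\bw$, and the \emph{order} $\ord m:=\ord_\sigma m$, for $\sigma\supset\bw$, lies in $[0,k]$.

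Let $\sn$ be an affine function with primitive integral slope that vanishes on $\bw$. Crossing from $\{\sn>0\}$ to $\{\sn<0\}$ acts by
\[
\Theta_\bw(z^e)=z^ef_\bw^{\sn(e)} .
\]
The following conditions hold.
\begin{enumerate}
\item[(D1)] The part of $f_\bw$ of order zero is $1$ for an ordinary wall and $f_{\rho,v}$ for a slab in $\rho$. For a slab, $z^{m_v}f_\bw$ is independent of $v$ up to a constant factor, where $z^{m_v}$ has order zero.
\item[(D2)] Discarding the terms of order $k$ from $\sD_k$ gives $\sD_{k-1}$, up to subdivision and trivial walls.
\item[(D3)] Let $\fj$ be a joint of $\sD_k$, let $\tau$ be the smallest cell containing it, and use the chart at any vertex $v\in\tau$. The terms of the walls containing $\fj$ have $\ord_\sigma\ge0$ for all $\sigma\supset\tau$. The composition of the $\Theta_\bw$ around $\fj$ multiplies each $z^m$ by $1$, modulo the ideal $I$ of monomials with $\max_{\sigma\supset\tau}\ord_\sigma>k$.
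\end{enumerate}
In (D3) negative powers are expanded as geometric series. This is legitimate because, for small $\epsilon>0$, the linear function
\begin{equation}\label{eq:height}
\textstyle\sum_{\sigma\supset\tau}\ord_\sigma+\epsilon\sum_{\sigma\ni v}\ord_\sigma
\end{equation}
is positive on all terms at $\fj$.

\subsection{Theta functions and analytic models}\label{ss:theta}
A point of $B$ is \emph{generic} if it lies in the interior of a maximal cell and on no rational hyperplane. We use the following results of \cite[\S\S2--5 and App.~A]{GHS}.
\begin{enumerate}
\item[(T1)] The diagram defines a flat projective deformation $(\fX,\fL)$ of $(X_0,L)$ over $\CC[[q]]$. The module $H^0(\fL^d)$ has a basis $\vartheta_p$, $p\in B(\frac1d\Z)$. Modulo $q^{k+1}$ and away from codimension two, $\fX$ is covered by a torus for each chamber of $\sD_k$ and a hypersurface $Z_+Z_-=q^{\kappa_\rho}f_\bw$ for each slab. Here $\kappa_\rho>0$ is the kink of $\varphi$. For generic $x$, restriction to the tori of the chambers containing $x$ is a ring homomorphism. It sends $\vartheta_p$ to a series $\vartheta_p(x)$ in monomials of degree $d$.

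\item[(T2)] Let $x_\pm$ lie in the chambers of $\sD_k$ on the sides $\pm\sn>0$ of a wall $\bw$. Then $\Theta_\bw$ carries the part of $\vartheta_p(x_+)$ with $\sn(e)\ge0$ to the same part of $\vartheta_p(x_-)$, modulo monomials of order $>k$ on the cell of $x_-$.

\item[(T3)] The series $\vartheta_p(x)$ is the sum of the final monomials of the \emph{jagged paths} from $p$ to $x$. Such a path consists of segments in maximal cells, each carrying a monomial $cz^e$ of degree $d$ and moving directly away from the point $\bar e/d$. The first monomial is the restriction of $\vartheta_p$ to a component of $X_0$, so it has order zero and $\bar e/d=p$. On crossing a wall, the monomial is replaced by one of the summands of its image under $\Theta_\bw$.
\end{enumerate}

Fix $d_0$ such that $L^d$ is very ample and has no higher cohomology for $d\ge d_0$. A \emph{model of order $N$} is a proper flat analytic family $\pi\colon\mathcal X\to\mathbb D$ over a disk, with a line bundle, which is isomorphic to $(\fX,\fL^{d_0})$ modulo $q^N$.

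\begin{lemma}\label{lem:models}
Models of every order exist. If $\fX$ is the completion of a proper flat analytic family $\mathcal X$, then $\mathcal X$ underlies a model of every order, after shrinking the disk.
\end{lemma}

\begin{proof}
For the first claim, apply Artin approximation \cite{Art} to the formal arc in the Hilbert scheme defined by $\fL^{d_0}$.

For the second, the class $c_1(L^{d_0})\in(R^2\pi_*\Z)_0$ maps to zero in $H^2(\mathcal O_{\mathcal X}/q^k)$ for all $k$. By Grauert's comparison theorem it maps to zero in $(R^2\pi_*\mathcal O)_0$, so it is the class of a line bundle near $X_0$. Modulo $q^k$, this bundle differs from $\fL^{d_0}$ by the exponential of a class in $H^1(\mathcal O_{\mathcal X}/q^k)$. For $k\gg N$ the reduction of this class modulo $q^N$ lifts to $(R^1\pi_*\mathcal O)_0$, by the same theorem. Twist the bundle by this lift.
\end{proof}

\section{Convex potentials and the areas of walls}\label{sec:area}

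\subsection{Admissible potentials}\label{ss:adm}
A \emph{potential} is a collection $K_v=\varphi_v+g$, where $g$ is a continuous function on $B$. Let $W_v\subset U_v$ be the open set where $K_v$ is smooth with positive definite Hessian, and put $B_0=\bigcup_vW_v$. For an affine function $\ell$ put
\[
a_\ell(e)=h-\ell(e).
\]
For $x\in W_v$, let $\ell_x$ be the affine function tangent to $K_v$ at $x$. The \emph{area} of $e$ at $x$ is $a_x(e)=a_{\ell_x}(e)$. For the Hessian metric, the gradient of $x\mapsto a_x(m)$ is the constant vector $-\bar m$.

\begin{definition}\label{def:adm}
A potential is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] each $K_v$ is locally strictly convex on $U_v$;
\item[(A2)] whenever $y$ is affine on $\rho$ and $g-y$ attains its minimum on $\rho$ at $x$, the maximum of $y$ on $\Delta(\rho)$ is attained at $m_v$ for some vertex $v$ of $\tau_x$.
\end{enumerate}
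\end{definition}

By (A1) and compactness, $g$ is Lipschitz and strictly convex on each cell. Condition (A2) is vacuous for $x\in\Int\rho$. Admissible potentials are constructed in Appendix \ref{app}. On $B_0$ the two conditions say only that the initial slab functions are exponentially close to $1$:

\begin{lemma}\label{lem:adm}
If $K$ is admissible, then
\begin{equation}\label{eq:init}
a_x(m)>0\quad\text{for }x\in W_v\cap\rho\text{ and every term }m\text{ of }f_{\rho,v}.
\end{equation}
Conversely, if a potential satisfies \eqref{eq:init} on an open set $W\subset W_v$, then it satisfies (A1), in every chart, and (A2) at the points of $W$. In particular, if $g$ defines an admissible potential and $g'\in C_c^\infty(W_v)$, then so does $g+\epsilon g'$ for small $|\epsilon|$.
\end{lemma}

\begin{proof}
Let $x\in W_v\cap\Int\rho$ and let $v'$ be a vertex of $\rho$. The derivative of $K_{v'}$ in the direction $\zeta$ jumps at $x$ by
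\[
\kappa_\rho+\dd g|_{\sigma_+}(\zeta)-\dd g|_{\sigma_-}(\zeta_{v'}).
\]
This vanishes for $v'=v$. By \eqref{eq:mono} it therefore equals $\dd g(m_v-m_{v'})$, which is the area of the order zero exponent $m_{v'}-m_v$.

So (A1) gives $a_x(m)\ge0$ for all terms $m$ of $f_{\rho,v}$. By continuity this holds on $W_v\cap\rho$. The vector $\bar m$ points into $\rho$ at each such $x$, and the area strictly decreases in that direction. This proves \eqref{eq:init}.

For the converse, let $x\in W$ and $v'\in\tau_x$. Near $x$, the function $K_{v'}$ is strictly convex on each cell and its jumps are non-negative. Hence it is convex along generic segments, so it is convex, and strictly so. If $g-y$ is minimal on $\rho$ at $x$, then $y=\dd g_x+\nu$, where $\nu$ is maximal on $\rho$ along $\tau_x$. Both summands are maximal on $\Delta(\rho)$ at $m_v$, by \eqref{eq:init} and \eqref{eq:max}. This gives (A2). The last claim follows because \eqref{eq:init} is an open condition on the support of $g'$.
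\end{proof}

From now on $K$ is admissible. If $x\in W_v\cap W_{v'}\cap\rho$, then \eqref{eq:init} forces $m_v=m_{v'}$. By \eqref{eq:mono} and the normalization of the slab functions, the identification of the charts at $v$ and $v'$ and of their monomials is then the same over all cells through $x$. So $B_0$ is an integral affine manifold with a Hessian metric, and the monomials form a local system on it.

We also need areas at singular points.

\begin{definition}
A \emph{frame} at $x\in B$ is a pair $(v,\ell)$ such that $v$ is a vertex of $\tau_x$, the affine function $\ell$ supports $K_v$ at $x$, and $a_\ell(m)\ge0$ for all terms $m$ of $f_{\rho,v}$ and all $\rho\ni x$.
\end{definition}

For a frame at $x$ and $\sigma\ni x$, the affine function $y=(\ell-\varphi_v)|_\sigma$ supports $g|_\sigma$ at $x$, and
\begin{equation}\label{eq:areacell}
a_\ell(e)=\ord_\sigma e-y(e).
\end{equation}
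By \eqref{eq:init}, $(v,\ell_x)$ is a frame when $x\in W_v$.

\begin{lemma}\label{lem:frame}
If $\ell$ supports $K_v$ at $x$ and $(\ell-\varphi_v)|_{\tau_x}$ is maximal at $v$, then $(v,\ell)$ is a frame. Every point has a frame.
\end{lemma}

\begin{proof}
For $\rho\ni x$, condition (A2) and \eqref{eq:max} show that $(\ell-\varphi_v)|_\rho$ is maximal on $\Delta(\rho)$ at $m_v$. This is the first claim. For the second, let $y$ support $g|_{\tau_x}$ at $x$, and let $v$ be a vertex maximizing $y$. By the Hahn--Banach theorem, $y+\varphi_v|_{\tau_x}$ extends to an affine function supporting $K_v$ at $x$.
\end{proof}

\subsection{Scattering at a joint}
Let $\fj,\tau,v$ be as in (D3). A term $m$ of a wall $\bw\supset\fj$ is \emph{outgoing} if $\bar m$ is not tangent to $\fj$ and $-\bar m$ points from $\fj$ into $\bw$.

\begin{lemma}\label{lem:joint}
Let $k\ge1$ and let $m$ be a term of order $k$ of a wall $\bw\supset\fj$ of $\sD_k$.
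\begin{enumerate}
\item If $m$ is outgoing and $\bar m$ is not tangent to $\tau$, then $m$ is a sum of terms at $\fj$ of order $<k$.
\item The same holds if $\dim\tau=n$ and $m$ is outgoing, but is not a term of a wall opposite to $\bw$ at $\fj$.
\item Suppose that $\tau=\rho$ and that $z^m$ has different coefficients in the two slabs at $\fj$. Then $m$ is a sum of terms at $\fj$, each of which has order $<k$ or belongs to an ordinary wall.
\end{enumerate}
\end{lemma}

\begin{proof}
By convexity of $\varphi_v$, the order of an outgoing term is $\max_{\sigma\supset\tau}\ord_\sigma$. The order of any other term is $\min_{\sigma\supset\tau}\ord_\sigma$. In particular no outgoing monomial lies in $I$.

The composition around $\fj$ multiplies $z^{m'}$ by $1+\sum_i\sn_i(m')(f_{\bw_i}-1)$, plus monomials whose exponents are sums of at least two terms. Suppose that an outgoing term is not such a sum. By (D3) it must be a term of a second wall. Its direction is tangent to both walls but not to $\fj$. So the second wall is opposite to the first, and the term is not outgoing there. This proves (2), since in that case all terms have positive order on the same cell.

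By induction on the value of \eqref{eq:height}, it also shows that every outgoing term is a sum $\sum m_i$ of terms that are not outgoing. In case (1), strict convexity of $\varphi_v$ gives
\[
\textstyle\sum_i\ord m_i\le\min_{\sigma\supset\tau}\ord_\sigma m<\max_{\sigma\supset\tau}\ord_\sigma m=k .
\]

For (3), let $r,r'$ be the parts of order $k$ of the two slab functions. Their product with any monomial at $\fj$ of positive order lies in $I$. So, modulo $I$, deleting $r$ changes the slab automorphism by $z^{m'}\mapsto z^{m'}(1-\sn(m')r/f_{\rho,v})$, and this map commutes with all wall crossings at $\fj$. The same holds for $r'$, with $-\sn$ in place of $\sn$. Choose $m'$ with $\sn(m')=1$, and let $Y$ be the multiplier of $z^{m'}$ after $r$ and $r'$ have been deleted. Then (D3) reads $r-r'\equiv f_{\rho,v}(1-Y)$ modulo $I$. Every exponent on the right is a sum of the stated kind.
\end{proof}

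\subsection{Positivity of areas}

\begin{theorem}\label{thm:pos}
Let $x$ be any point of a wall $\bw$ of $\sD_k$, and let $(v,\ell)$ be a frame at $x$. Then $a_\ell(m)\ge0$ for every term $m$ of $\bw$ in the chart at $v$.
\end{theorem}

\begin{proof}
We use induction on $k$. For $k=0$ this is the definition of a frame. By (D2) we need only treat terms of order $k\geq 1$.

\emph{Step 1: ordinary walls.} Let $\bw\subset\sigma$. We may assume $\bar m\ne0$. Choose $x_i\in\Int\bw$ tending to $x$, such that the rays $x_i+\R_{\ge0}\bar m$ avoid the faces of dimension $\le n-3$ and the joints parallel to $\bar m$. Follow each ray for as long as it lies in walls that are contained in the hyperplane of $\bw$ in $\sigma$ and have $m$ as a term. It stops at a point $x_i'$ of a joint at which $m$ is outgoing. If this joint meets $\Int\sigma$, Lemma \ref{lem:joint}(2) applies. Otherwise Lemma \ref{lem:joint}(1) applies, because $x_i\in\Int\sigma$.

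After passing to a subsequence, the joint $\fj$ is fixed and $x_i'\to x'=x+s\bar m$ with $s\geq0$. Choose a frame $(v',\ell')$ at $x'$, equal to $(v,\ell)$ if $s=0$. In the chart at $v'$, the exponent $m$ is a sum of terms of lower order of walls through $x'$. So $a_{\ell'}(m)\ge0$ by induction. By \eqref{eq:areacell} and the monotonicity of the subgradients of $g|_\sigma$, we get $a_\ell(m)\ge a_{\ell'}(m)\geq 0$.

\emph{Step 2: slabs.} Let $\bw\subset\rho$ and write $\bar m=u-m_v$. By (D1), the vector $u$ labels this monomial in all charts. For an affine function $y$ on $\rho$ put
\[
H(y)=\max_{\Delta(\rho)}y,\qquad\beta(y)=k-y(u)+H(y).
\]
For a frame $(v',\ell')$ at a point of $\rho$, the function $y'=(\ell'-\varphi_{v'})|_\rho$ satisfies $H(y')=y'(m_{v'})$. So the area of our monomial in that frame is $\beta(y')$.

Let $\Sigma$ be the union of the slabs in $\rho$ in which the monomial occurs. Call a facet of $\rho$ with outer normal $\nu$ \emph{polar} if $\nu(u)>H(\nu)$. Let $Z\subset\rho$ be the union of the polar facets and of the joints across which the coefficient of the monomial changes. Both $\Sigma$ and $Z$ are closed. We claim that
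\begin{equation}\label{eq:claim}
\beta(y')\ge0\quad\text{for every frame at a point }x'\in\Sigma\cap Z .
\end{equation}
If $x'$ lies on a joint where the coefficient changes, this follows from Lemma \ref{lem:joint}(3), Step 1 and induction. Otherwise the monomial occurs in all slabs of $\rho$ through $x'$, and $x'$ lies on a joint in a polar facet. That facet contains $v'$, so $\nu(u-m_{v'})=\nu(u)-H(\nu)>0$. The term is thus outgoing and not tangent to the facet. Lemma \ref{lem:joint}(1) and induction give \eqref{eq:claim}.

Now put $y_0=(\ell-\varphi_v)|_\rho$ and suppose that $\beta(y_0)<0$. Then $y_0(u)-H(y_0)>k$, so $\beta(ty_0)<0$ for all $t\ge1$. Let $x(t)$ be the unique minimizer of $g-ty_0$ on $\rho$. It depends continuously on $t$, and $x(1)=x$.

Since $g$ is Lipschitz, for large $t$ the point $x(t)$ lies in the face where $y_0$ is maximal. The linear part of $y_0$ is a non-negative combination of the outer normals of the facets containing this face. By \eqref{eq:max}, $H$ is linear on the cone that they span. So one of these facets is polar, and the path meets $Z$. Let $t_1$ be the first time it does, and put $x_1=x(t_1)$. Then $x_1\in\Sigma$, and $t_1>1$ by \eqref{eq:claim}.

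Let $v_1$ be a vertex of $\tau_{x_1}$ maximizing $y_0$ on that cell. For $t<t_1$ close to $t_1$ we have $x(t)\in U_{v_1}$. The sum rule for subdifferentials \cite[Thm.~23.8]{Roc} gives an affine function $\ell^t$, supporting $K_{v_1}$ at $x(t)$, such that up to a constant
\[
ty_0=(\ell^t-\varphi_{v_1})|_\rho+\nu^t .
\]
Here $\nu^t$ is a non-negative combination of outer normals of facets through $x(t)$. These facets contain $x_1$ and are not polar.

Subgradients are locally bounded, so we may pass to a limit as $t\uparrow t_1$. We obtain $t_1y_0=y_1+\nu$ up to a constant. Here $y_1=(\ell_1-\varphi_{v_1})|_\rho$ for some $\ell_1$ supporting $K_{v_1}$ at $x_1$, and $\nu$ is a non-negative combination of non-polar normals at $x_1$. As $\nu$ is constant on $\tau_{x_1}$, Lemma \ref{lem:frame} shows that $(v_1,\ell_1)$ is a frame. The function $y_1$ and all these normals are maximal on $\Delta(\rho)$ at $m_{v_1}$. Therefore
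\[
0>\beta(t_1y_0)=\beta(y_1)+\nu(m_{v_1})-\nu(u)\ge\beta(y_1),
\]
which contradicts \eqref{eq:claim}.
\end{proof}

\subsection{Theta functions as peak sections}\label{ss:peak}
In the chart at $v$ put $D(p,x)=K_v(p)-\ell_x(p)$ and $e_p=(dp,d,d\varphi_v(p))$. Then
\begin{equation}\label{eq:ep}
a_x(e_p)+d\,g(p)=d\,D(p,x).
\end{equation}
On a ball whose closure lies in $W_v$, the quantity $D(p,x)$ is comparable to $|p-x|^2$. We use the maximum norm on exponents.

\begin{prop}\label{prop:peak}
Every point of $W_v$ is the center of an open ball $U\Subset W_v$ with the following properties, for some $c>0$.
\begin{enumerate}
\item The terms of all walls of all $\sD_k$ that meet $U$ lie in the monoid
\[
P_U=\{m:\ a_x(m)\ge c|m|\text{ for all }x\in U\}.
\]
For each $d$ and $p$, the exponents of all $\vartheta_p(x)$ with $x\in U$ generic lie in one translate of $P_U$.
\item For each closed ball $C\subset U$ there is $c_0\in(0,c]$, independent of $d$, such that for all $p\in B(\frac1d\Z)$ and generic $x\in C$,
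\begin{equation}\label{eq:peak}
\vartheta_p(x)=b_pz^{e_p}+\big(\text{monomials $z^e$ with }a_x(e)+d\,g(p)\ge c_0\big).
\end{equation}
Here $b_p$ is a non-zero constant if $p\in U$, and the first summand is absent if $p\notin U$.
\end{enumerate}
We call such balls \emph{small}.
\end{prop}

\begin{proof}
Suppose that $y_1,y_2$ support a convex function at points $x_1\neq x_2$, and that $x_1\in[b,x_2]$. Then $y_1-y_2$ is non-negative at $x_1$ and non-positive at $x_2$. Hence
\begin{equation}\label{eq:gain}
(y_1-y_2)(b)\ge(y_1-y_2)(x_1)\ge0 .
\end{equation}
Take a jagged path from $p$ to $x$. Choose a frame at its endpoints and at each crossing, and follow the quantity $a_\ell(e)+d\,g(p)$ along the path. It vanishes at $p$. It does not decrease along a segment, by \eqref{eq:areacell} and \eqref{eq:gain} with $b=\bar e/d$. At a crossing, $e$ changes by a sum of terms of the wall, so it does not decrease there either, by Theorem \ref{thm:pos}. Thus every exponent of $\vartheta_p(x)$ satisfies
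\begin{equation}\label{eq:thetapos}
a_x(e)+d\,g(p)\ge0 .
\end{equation}

Let $g_i\in C_c^\infty(W_v)$ equal the $i$-th coordinate on a ball $U$ about the given point. By Lemma \ref{lem:adm}, Theorem \ref{thm:pos} and \eqref{eq:thetapos} apply to $g\pm\epsilon g_i$ for some $\epsilon>0$. This gives $a_x(m)\ge\epsilon|\bar m|$ for the terms of walls through $x\in U$. It gives $a_x(e)\ge\epsilon|\bar e|-O(d)$ for the exponents of $\vartheta_p(x)$. After shrinking $U$, the same bounds hold with $\epsilon/2$ at every point of $U$, for all these exponents at once. Since $|h|\le|a_x(e)|+O(|\bar e|+d)$, we obtain (1).

For (2), use the frames $(v,\ell_{x'})$ at all points $x'\in\bar U$. A path whose exponent changes at a point of $U$ gains at least $c$ there. Suppose that the exponent does not change in $U$. If the path is not contained in $U$, it ends with a straight segment from some $x_1\in\partial U$ to $x$. By \eqref{eq:gain} for $K_v$, it gains at least $d\,D(x_1,x)$ on this segment, and $D$ has a positive minimum on $\partial U\times C$. The only remaining path is the segment from $p\in U$ to $x$, which contributes $b_pz^{e_p}$.
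\end{proof}

\section{From scattering diagrams to asymptotic solutions}\label{sec:formal}

\subsection{The semi-flat manifold}\label{ss:sf}
On $W_v\cap W_{v'}$ the monomials of the two charts are related by $z_v^e=s_{vv'}(e)z_{v'}^e$, where $\log|s_{vv'}|$ is locally the pairing with an affine function. By a partition of unity, write these affine functions as $\psi_v-\psi_{v'}$ with $\psi_v\in C^\infty(W_v)$. For unitary gluing data one can take $\psi_v=0$.

Let $z_j=e^{w_j}$ be the monomials of the basis vectors of $M$, and let $|q|=e^{-1/\hbar}$. The \emph{semi-flat manifold} $\Xsf\to B_0$ is the torus bundle whose fiber over $x\in W_v$ is
\[
\operatorname{Re}w=\dd(K_v/\hbar+\psi_v)_x .
\]
Over a compact set and for small $\hbar$, the $z_j$ are local coordinates, and they define the semi-flat complex structure. The monomials of degree $d$ are sections of the $d$-th power of a holomorphic line bundle. It has the metric
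\[
\|z^e\|=\exp\big(-a_x(e)/\hbar+\psi_{v,x}(e)\big),
\]
where $\psi_{v,x}$ is the affine function tangent to $\psi_v$ at $x$. The Legendre transform shows that its Chern form is $\osf=\frac1{2\pi}\sum_j\dd x_j\wedge\dd\arg z_j$. All estimates below are taken in the coordinates $(x,\arg z)$ and are uniform in $\arg q$.

A \emph{series} on an open set is a formal sum $\sum_e c_e(x,\hbar)z^e$ of fixed degree with two properties. Its exponents locally satisfy $a_x(e)\ge c|e|-c'$ for some $c,c'>0$. Each derivative of each coefficient is locally bounded by a power of $\hbar^{-1}$.

Fix a smooth function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The \emph{truncation}
\[
\Big[\sum c_ez^e\Big]_E=\sum\chi(a_x(e)-E)\,c_ez^e
\]
is a locally finite sum and does not depend on the chart. Truncation commutes with products and derivatives up to an error $O(e^{-(E-c)/\hbar})$ in every $C^l$ norm. Here $c$ depends on the series and the compact set, but not on $E$.

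\subsection{Averaging the wall crossings}\label{ss:avg}
Let $U$ be a small ball. For $m\in P_U\setminus\{0\}$ and a complex affine function $\sn$, let $z^m\partial_{\sn}$ be the derivation $z^e\mapsto\sn(e)z^{e+m}$. Infinite sums of these form a pro-nilpotent Lie algebra, with group $\GG_U$. Truncating at area $E$ at a fixed point of $U$ gives a finite-dimensional nilpotent quotient. By Proposition \ref{prop:peak}, we have $\Theta_\bw=\exp(\log f_\bw\,\partial_{\sn})\in\GG_U$ for all walls meeting $U$.

\begin{lemma}\label{lem:transport}
Fix a generic point $x_*\in U$. For generic $x\in U$, the product of the wall crossings of $\sD_k$ along a path in $U$ from $x_*$ to $x$ converges as $k\to\infty$. The limit $\Theta_x\in\GG_U$ does not depend on the paths, and $\vartheta_p(x)=\Theta_x\vartheta_p(x_*)$.
\end{lemma}

\begin{proof}
Only finitely many exponents in $P_U$, or in a translate of it, survive truncation at area $E$. For large $k$ they all have order $\le k$ on every $\sigma\ni v$. By (D2) the truncated products then do not depend on $k$. By (D3) the truncated product around a joint fixes the monomials of degree zero. It also fixes $z^e$ when $\bar e/d$ lies on the joint, so it is trivial. As $U$ is convex, this gives independence of the path. The last claim follows from (T2), applied with both signs of $\sn$.
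\end{proof}

Fix a smooth radial probability density supported in the unit ball of $\R^n$. Using the Hessian metric at $x$ and the affine structure, rescale it to a probability measure $\mu_x$ on the ball of radius $\hbar^{1/2}$ about $x$.

\begin{lemma}\label{lem:mean}
If $\mu_x$ is supported in $U$, there is a unique $G(x)\in\GG_U$ with
\[
\int\log\big(\Theta_{x'}G(x)^{-1}\big)\,\dd\mu_x(x')=0 .
\]
In each nilpotent quotient, $G(x)$ is a polynomial in the masses $\mu_x(\mathfrak u)$ of the chambers $\mathfrak u$ of some $\sD_k$ in $U$.
\end{lemma}

\begin{proof}
In a nilpotent quotient, $\Theta_{x'}$ is constant on these chambers, so the integral is a finite sum. Multiplying $G$ by a central element $e^Z$ changes it by $-Z$. Both claims follow by induction along the central series.
\end{proof}

Put
\[
A=\dd G\,G^{-1},\qquad\hat\vartheta_p=G\,\vartheta_p(x_*).
\]
A change of $x_*$ multiplies all $\Theta_{x'}$, and hence $G$, on the right by the same constant. By uniqueness, $A$ and $\hat\vartheta_p$ depend neither on $x_*$ nor on $U$. They are therefore series defined over any compact subset of $B_0$, for small $\hbar$.

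For $\gamma\in\GG_U$ and generic $x$ we have $\gamma\vartheta_p(x_*)=\gamma\Theta_x^{-1}\vartheta_p(x)$. The non-zero elements of $P_U$ have area at least $c_0$. So $\gamma\vartheta_p(x_*)$ has the form \eqref{eq:peak} for all generic $x\in C$, and by continuity for all $x\in C$. This applies in particular to $\hat\vartheta_p$.

On series of degree zero, write $A=\sum_jA_j\,\partial/\partial w_j$ and $A_j=\sum_i\mathsf a_{ji}\,\dd\operatorname{Re}w_i$. Define
\[
\hat\alpha=\sum_m z^m\hat\alpha_m=-(1+\mathsf a/2)^{-1}A,\qquad\hat\phi=\hat\alpha^{0,1}.
\]
Let $u$ be a series of degree zero with constant coefficients, and put $\hat u=Gu$. The chain rule gives
\begin{equation}\label{eq:CR}
\dd\hat u=\frac{\partial\hat u}{\partial w}\,(\dd w+A)=\frac{\partial\hat u}{\partial w}\,(1+\mathsf a/2)\,(\dd w-\hat\phi),
\end{equation}
where $\partial/\partial w$ acts only on the monomials.

\begin{prop}\label{prop:modes}
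On a compact set, $\hat\alpha_m$ is supported within $O(\hbar^{1/2})$ of the walls of some $\sD_k$, and it satisfies \eqref{eq:modes}.
\end{prop}

\begin{proof}
By Lemma \ref{lem:mean}, the coefficient $A_m$ is a combination of the forms $\dd\mu_x(\mathfrak u)$ with bounded coefficients. So it is $O(\hbar^{-1/2})$ and has the stated support. The coefficients of $\mathsf a$ are then $O(\hbar^{1/2})$. Thus $\hat\alpha_m+A_m$ is bounded and supported in a set of volume $O(\hbar^{1/2})$.

Take $R$ large. The $R\hbar^{1/2}$-neighborhood of the joints has volume $O(\hbar)$, so it contributes $O(\hbar^{1/2})$ to $A_m$ in $L^1$. Outside it, the support of $\mu_x$ meets at most one wall $\bw$. Take $x_*$ on its side $\sn>0$, and put $\chi_\bw(x)=\mu_x\{\sn>0\}$. Then $G=\Theta_\bw^{1-\chi_\bw}$, and so
\[
A=-\dd\chi_\bw\otimes\log f_\bw\,\partial_{\sn}
\]
in the nilpotent quotient. The function $\chi_\bw$ differs from the indicator function of $\{\sn>0\}$ only within $O(\hbar^{1/2})$ of the hyperplane. By Stokes' theorem, the part of $\dd\chi_\bw$ over $\bw$ is $\delta_\bw+O(\hbar^{1/2})$ as a current.
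\end{proof}

\section{From asymptotic solutions to compact complex manifolds}\label{sec:exact}

\begin{theorem}\label{thm:embed}
Let $C\subset B_0$ be compact, and let $E>0$ and $l\ge0$. There is $N$ such that, for every model of order at least $N$ with fibers $X_q$ and all small $q$, the following hold.
\begin{enumerate}
\item The part of $\Xsf$ over a neighborhood of $C$ has a smooth open embedding $F$ into the smooth locus of $X_q$, depending smoothly on $\arg q$. The pulled-back complex structure is given by a solution $\phi$ of \eqref{eq:MC}, and $\phi=[\hat\phi]_{E+1}+O(e^{-E/\hbar})$ in $C^l$.
\item There is a K\"ahler form $\omega$ on $X_q$, in the class of the polarization, such that $F^*\omega-\osf$ is exponentially small in $C^l$ over $C$.
\end{enumerate}
\end{theorem}

The proof occupies \S\S\ref{ss:approx}--\ref{ss:kahler}.

\subsection{The approximate embedding}\label{ss:approx}
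Choose compact sets with $C\subset\Int C'$ and $C'\subset\Int C''\subset C''\subset B_0$. Cover $C''$ by the interiors of finitely many closed balls as in Proposition \ref{prop:peak}(2), with a common constant $c_0$. Fix a large constant $R$, and then a large multiple $d$ of $d_0$.

Every point of $C''$ lies in a ball $V$ of radius $R/d$ about a point $p_0\in B(\frac1d\Z)$. Let $p_1,\dots,p_n$ be the points obtained from $p_0$ by adding $1/d$ times the basis vectors. For large $d$ we have $d\,D(p_j,x)\le c_0/4$ on $V$. By \eqref{eq:ep} and \eqref{eq:peak},
\begin{equation}\label{eq:unit}
\gamma\vartheta_{p_j}(x_*)=b_{p_j}z^{e_{p_j}}\big(1+\text{monomials of area}\geq 3c_0/4\text{ on }V\big)
\end{equation}
for $0\le j\le n$ and all $\gamma\in\GG_U$. So $u_p=\vartheta_p(x_*)/\vartheta_{p_0}(x_*)$ and $\hat u_p=Gu_p$ are series on $V$.

Embed $\fX$ in $\PP^r$ by the $\vartheta_p$. For large $E'$ and small $\hbar$, the sections $[\hat\vartheta_p]_{E'}$ define a smooth map
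\[
\Phi\colon\Xsf|_{C''}\to\PP^r .
\]
From now on $c$ denotes constants that may depend on $C''$, $d$ and $l$, but not on $E'$, on $N$ or on the model. We write $\approx$ for equality up to $O(e^{-(E'-c)/\hbar})$, together with as many derivatives as are needed (at most $l+3$). The affine coordinates of $\Phi$ over $V$ are $\approx[\hat u_p]_{E'}$.

\subsection{A Jacobian identity}
Let $Q=(Q_1,\dots,Q_s)$ be a basis of the forms of one fixed large degree vanishing on $\fX$. Let $S$ be a matrix whose rows generate the relations among them. Dehomogenize at $p_0$. For a subset $\Lambda\subset\{1,\dots,s\}$ of size $r-n$, consider the products of a maximal minor of the Jacobian matrix of $(Q_j)_{j\in\Lambda}$ with a maximal minor of the columns of $S$ outside $\Lambda$. Let $J_1,J_2,\dots$ be the finite list of all such products.

\begin{lemma}\label{lem:jac}
Near any point of $V$ there are series $\hat h_i$ with $\sum_i\hat h_iJ_i(\hat u)=1$. Moreover $Q(\hat u)=0$.
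\end{lemma}

\begin{proof}
We first check that the generic fiber $\fX_\eta$ is normal. The fiber $X_0$ is locally a Cartier divisor in a normal toric variety. So it is Cohen--Macaulay, and so is $\fX_\eta$. By the local equations in (T1), a power of $q$ lies in the Jacobian ideal of $\fX$ away from a subset of codimension two in $X_0$. So $\fX_\eta$ is smooth in codimension one, and Serre's criterion applies.

Choose a rational polytope $\Pi\subset\dd K_v(V)$ containing the image of the given point in its interior. Let $\mathcal A$ be the ring of sums $\sum c_mz^m$, with $c_m\in\CC$, in which $\min_{y\in\Pi}(h-y(\bar m))\to\infty$. This is the affinoid algebra over $\CC((q))$ of the polytopal domain $\Pi$ in the torus. It contains the $u_p$, and $Q(u)=0$ by (T1). So $u$ defines a morphism $\operatorname{Spec}\mathcal A\to\fX_\eta$.

Take a closed point of $\operatorname{Spec}\mathcal A$, and make it rational by a finite extension of the base field. Its completed local ring is a power series ring in $n$ variables. By \eqref{eq:unit}, the determinant of $(\partial\log u_{p_j}/\partial w_i)$ is a unit in $\mathcal A$. So the completed local ring of $\fX_\eta$ at the image point surjects onto this power series ring. By normality it is a domain of dimension $n$. The surjection is therefore an isomorphism, and $\fX_\eta$ is smooth at the image point.

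At a smooth point, some $(Q_j)_{j\in\Lambda}$ form a basis of the conormal space, which is presented by $S$. So some $J_i$ does not vanish there. Hence the $J_i(u)$ generate the unit ideal, say $\sum h_iJ_i(u)=1$ with $h_i\in\mathcal A$. The $h_i$ are series over the interior of $\Pi$. Apply the ring automorphism $G$ to this identity and to $Q(u)=0$.
\end{proof}

\subsection{The exact solution}
Take a model of order $N\ge E'$. Since $H^1(L^d)=0$, the $\vartheta_p$ modulo $q^N$ lift to sections that embed the model in $\PP^r$. By flatness, $Q$ and $S$ have analogues $Q'$ and $S'$ with convergent coefficients, congruent to them modulo $q^N$, such that $X_q=\{Q'=0\}$ and $S'Q'=0$. Let $J_i'$ be the corresponding products of minors. Truncating the identities of Lemma \ref{lem:jac} and using compactness, we get
\[
Q'\circ\Phi\approx0,\qquad\max_i|J_i'\circ\Phi|\ge e^{-c/\hbar}.
\]
Also, the affine coordinates of $\Phi$ and their derivatives are $O(e^{c/\hbar})$.

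Fix a point of the image of $\Phi$, and let $\Lambda$ belong to the largest $J'_i$ there. The polynomials involved have bounded degrees and coefficients. So on a ball of radius $e^{-c/\hbar}$, the functions $(Q'_j)_{j\in\Lambda}$ and $n$ of the affine coordinates form a holomorphic chart. The derivatives of this chart and of its inverse, up to any fixed order, are $O(e^{c/\hbar})$. Since the minor of $S'$ does not vanish on the ball, $X_q$ is cut out there by $(Q'_j)_{j\in\Lambda}$ alone.

It follows that the Fubini--Study nearest point projection onto $X_q$ is smooth within distance $e^{-c/\hbar}$ of this part of $X_q$, with derivatives $O(e^{c/\hbar})$. For large $E'$ we may compose it with $\Phi$. We obtain a smooth map $F\approx\Phi$ into the smooth locus of $X_q$.

Over $V$, let $t_j$ be a logarithm of the $p_j$-th affine coordinate of $F$, for $1\le j\le n$. By \eqref{eq:CR} and \eqref{eq:unit},
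\[
\dd t\approx[Y]_{E'}\,\big(\dd w-[\hat\phi]_{E'}\big),
\]
where $Y$ is a matrix of series and $Y-1$ has only monomials of positive area. Both $[Y]_{E'}-1$ and $[\hat\phi]_{E'}$ are exponentially small. So $F$ is a local diffeomorphism, and the pulled-back $(1,0)$-forms are spanned by $\dd w-\phi$, where
\[
\phi=-(\partial t/\partial w)^{-1}\pdb t\approx[\hat\phi]_{E'} .
\]
This complex structure is integrable, which is equation \eqref{eq:MC}. Taking $E'>E+c+1$ gives the estimate in Theorem \ref{thm:embed}(1).

It remains to prove that $F$ is injective over $C'$. Put $\theta_p=|q|^{dg(p)}[\hat\vartheta_p]_{E'}$, and rescale the coordinates of $\PP^r$ in the same way. Over $x$, by \eqref{eq:peak}, $\theta_p$ is the sum of a monomial of norm comparable to $e^{-dD(p,x)/\hbar}$, absent if $p\notin U$, and an error $O(e^{-c_0/2\hbar})$. There is a constant $R_0$, independent of $d$, such that $d\,D(p,x)\le R_0/d$ for some $p$. Hence
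\begin{equation}\label{eq:size}
e^{-R_0/(d\hbar)}\lesssim\max_p\|\theta_p\|\lesssim1 .
\end{equation}

Suppose that two points over $x,x'\in C'$ have the same image under $F$. Let $p_0$ index the largest rescaled coordinate of that image. By \eqref{eq:size}, both $d\,D(p_0,x)$ and $d\,D(p_0,x')$ are at most $2R_0/d$. So $x$ and $x'$ lie within $O(1/d)$ of $p_0$, with a constant independent of $R$. The Legendre transform is locally bi-Lipschitz. So, if $R$ was chosen large enough, every segment in the $w$-coordinates joining the two points lies over the ball $V$ about $p_0$. By \eqref{eq:unit}, the map $t-w$ is single-valued there and has exponentially small derivative. Thus $t$ is injective modulo $2\pi i\Z^n$ along these segments, and the two points coincide. This proves Theorem \ref{thm:embed}(1).

\subsection{The K\"ahler form}\label{ss:kahler}
Before fixing $d$, choose $\eta\in C^\infty(B_0)$ equal to $\delta$ near $C$ and to $-\delta$ outside a compact subset of $\Int C'$. Scale it so that $\delta>0$ is small and $K^*+\eta$ has positive definite Hessian in the Legendre dual coordinates, where $K^*$ is the Legendre transform of $K$. We require $R_0/d^2<\delta/2$.

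Write $\dd\dd^c=\frac i{2\pi}\partial\pdb$ for the complex structure of $X_q$, and identify $\Xsf|_{C'}$ with its image. Let $\omega_{\mathrm{FS}}$ be $1/d$ times the Fubini--Study form of the rescaled coordinates, and put $\xi=\frac1d\log\sum_p\|\theta_p\|^2$. By \eqref{eq:unit} and $F\approx\Phi$, the function $\xi-\frac1d\log\|z^{e_{p_0}}\|^2$ differs over $V$ from a potential of $\omega_{\mathrm{FS}}$ by an exponentially small function. Since $\phi$ is exponentially small, so is
\[
\omega_{\mathrm{FS}}-\dd\dd^c\xi-\osf .
\]
By the choice of $\eta$, the form $\omega_{\mathrm{FS}}+\dd\dd^c(2\eta/\hbar-\xi)$ is then positive over $C'$ for small $\hbar$.

By \eqref{eq:size}, we have $|\hbar\xi/2|\le R_0/d^2+O(\hbar)$. So $2\eta/\hbar-\xi$ tends to $+\infty$ over $C$ and to $-\infty$ near $\partial C'$. Using a regularized maximum, put
\[
\omega=\omega_{\mathrm{FS}}+\dd\dd^c\,\widetilde{\max}(0,\,2\eta/\hbar-\xi).
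\]
This extends by $\omega_{\mathrm{FS}}$ to a K\"ahler form on $X_q$, and it proves Theorem \ref{thm:embed}(2). \qed

\subsection{Proof of Theorem \ref{thm:main}}
Exhaust $B_0$ by increasing open sets $B^j\Subset B_0$. Apply Theorem \ref{thm:embed} to $C=\overline{B^j}$ with $E=l=j$, using a model of order at least $j$ from Lemma \ref{lem:models}. We get $F^j$, $\phi^j$ and $\omega^j$.

Choose $\hbar_j\downarrow0$ such that for $\hbar\le\hbar_j$ these objects are defined and satisfy two conditions over $B^j$. First,
\[
\|\phi^j-[\hat\phi]_{i+1}\|_{C^j}\le e^{-i/\hbar}\qquad(1\le i<j).
\]
Second, $(F^j)^*\omega^j$ and $\osf$ differ by at most $1/j$, both in $C^j$ and in total volume. For $\hbar_{j+1}<\hbar\le\hbar_j$, put $B_\hbar=B^j$ and take the $j$-th objects. This gives (1).

On a fixed compact set, $\phi_q=[\hat\phi]_{E+1}+O(e^{-E/\hbar})$ for every $E$. Taking Fourier coefficients shows that $\alpha_m-\hat\alpha_m=O(e^{-E/\hbar})$ for all $m$ and $E$. So (2) follows from Proposition \ref{prop:modes}.

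By flatness, the total volume of $X_q$ is $L^n/n!=\vol(B)$. The volume of $\osf$ over $B^j$ is $\vol(B^j)$, which tends to $\vol(B_0)$. This gives (3). The last assertion is Proposition \ref{prop:exist}. \qed

\appendix

\section{Existence of admissible potentials}\label{app}

\begin{prop}\label{prop:exist}
There are a closed polyhedral set $\sS\subset B$ of dimension at most $n-2$ and an admissible potential with $B_0\supset B\setminus\sS$.
\end{prop}

\begin{proof}
For $x$ in a cell $\tau$, consider all ways of writing $x=\sum\lambda_vv$ as a convex combination of the vertices of $\tau$. Let $\lambda(x)$ be the one minimizing $\frac12\sum\lambda_v^2$, and let $g_0(x)$ be the minimum. These do not depend on $\tau$. As the solution of a parametric quadratic program, $\lambda$ is continuous and piecewise affine. So $g_0$ is Lipschitz. It is strongly convex on each cell, because $x$ is a linear function of $\lambda$.

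Let $y$ be affine on $\rho$, and let $x$ minimize $g_0-y$. Then $\lambda(x)$ is the Euclidean projection of $(y(v))_v$ to the standard simplex, so $\lambda_v(x)=\max(y(v)-c,0)$ for some $c$. Consequently
\begin{equation}\label{eq:argmax}
\text{$y(v)$ and $\lambda_v(x)$ are maximal at the same vertices $v$ of $\rho$.}
\end{equation}
These vertices belong to $\tau_x$. By \eqref{eq:max}, every positive multiple of $g_0$ satisfies (A2).

The sets $O_v=\{\lambda_v>\lambda_{v'}\text{ for all }v'\ne v\}\subset U_v$ are open and disjoint. Let $\sS$ be the complement of their union in the $(n-1)$-skeleton. The map $y\mapsto x$ is piecewise affine and onto $\rho$. By \eqref{eq:argmax}, $\sS\cap\rho$ is the image of the non-maximal cones of the normal fan of $\rho$. So $\sS$ is polyhedral, of dimension at most $n-2$.

Put $K^0=\varphi+\epsilon g_0$. In every chart, the derivative of $K^0$ jumps across $\rho$ by at least $\kappa_\rho-O(\epsilon)$ per unit of normal displacement. So for small $\epsilon$ each $K^0_v$ is locally strongly convex on $U_v$.

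The sets $O_v$ and $\Int\sigma$ form an affine atlas of $B\setminus\sS$. On this manifold we apply Richberg's smoothing procedure \cite[Ch.~I, \S5.E]{Dem} in its real form. It consists of local convolutions and regularized maxima. Both commute with adding affine functions, so the procedure applies to multi-valued functions. It gives $K=\varphi+g$, smooth with positive definite Hessian on $B\setminus\sS$, such that $|g-\epsilon g_0|$ is smaller than any prescribed positive continuous function. We require $|g-\epsilon g_0|\le\operatorname{dist}(\cdot,\sS)^2$, and set $g=\epsilon g_0$ on $\sS$.

Suppose that $\ell$ supports $K^0_v$ at $x\in O_v\cap\rho$. By \eqref{eq:argmax}, $(\ell-\varphi_v)|_\rho$ is maximal only at $v$. Subdifferentials of convex functions are upper semicontinuous, jointly in the point and the function. So for a fine enough approximation the same holds for the tangent functions of $K_v$. This is \eqref{eq:init} on $O_v$. By Lemma \ref{lem:adm}, conditions (A1) and (A2) hold off $\sS$.

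Generic segments avoid $\sS$, so each $K_v$ is locally convex on all of $U_v$. A segment on which it is affine would lie in $\sS$, where $K=K^0$ is strictly convex. This proves (A1). At a point of $\sS$, the functions $g$ and $\epsilon g_0$ have the same directional derivatives on every cell, hence the same supporting functions. This proves (A2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Art} M.~Artin, \emph{On the solutions of analytic equations}, Invent. Math. \textbf{5} (1968), 277--291.

\bibitem{BL} H.~Blum and Y.~Liu, \emph{Valuative independence for Calabi--Yau varieties}, arXiv:2604.27890.

\bibitem{BK} P.~Buser and H.~Karcher, \emph{Gromov's almost flat manifolds}, Ast\'erisque \textbf{81} (1981).

\bibitem{CLM1} K.~Chan, N.~C. Leung and Z.~N. Ma, \emph{Scattering diagrams from asymptotic analysis on Maurer--Cartan equations}, J. Eur. Math. Soc. \textbf{24} (2022), 773--849.

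\bibitem{CLM} K.~Chan, N.~C. Leung and Z.~N. Ma, \emph{Smoothing, scattering, and a conjecture of Fukaya}, arXiv:2205.09926.

\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem{Elk} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{6} (1973), 553--603.

\bibitem{Fel} S.~Felten, \emph{Global logarithmic deformation theory}, Lecture Notes in Math., vol.~2373, Springer; arXiv:2310.07949.

\bibitem{Fuk} K.~Fukaya, \emph{Multivalued Morse theory, asymptotic analysis and mirror symmetry}, Graphs and patterns in mathematics and theoretical physics, Proc. Sympos. Pure Math., vol.~73, Amer. Math. Soc., 2005, pp.~205--278.

\bibitem{GHS} M.~Gross, P.~Hacking and B.~Siebert, \emph{Theta functions on varieties with effective anti-canonical class}, Mem. Amer. Math. Soc. \textbf{278} (2022), no.~1367; arXiv:1601.07081.

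\bibitem{GS} M.~Gross and B.~Siebert, \emph{From real affine geometry to complex geometry}, Ann. of Math. (2) \textbf{174} (2011), 1301--1428.

\bibitem{KS} M.~Kontsevich and Y.~Soibelman, \emph{Affine structures and non-Archimedean analytic spaces}, The unity of mathematics, Progr. Math., vol.~244, Birkh\"auser, 2006, pp.~321--385.

\bibitem{Li1} Y.~Li, \emph{Metric SYZ conjecture and non-Archimedean geometry}, Duke Math. J. \textbf{172} (2023), 3227--3255.

\bibitem{Li2} Y.~Li, \emph{Valuative independence and metric SYZ conjecture}, arXiv:2605.00516.

\bibitem{Roc} R.~T. Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

\bibitem{RS} H.~Ruddat and B.~Siebert, \emph{Period integrals from wall structures via tropical cycles, canonical coordinates in mirror symmetry and analyticity of toric degenerations}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{132} (2020), 1--82.

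\bibitem{SYZ} A.~Strominger, S.-T. Yau and E.~Zaslow, \emph{Mirror symmetry is $T$-duality}, Nuclear Phys. B \textbf{479} (1996), 243--259.

\end{thebibliography}

\end{document}
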